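\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{thmintro}{Theorem}
\newtheorem{corintro}{Corollary}

\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\dG}{\hat{G}}
\newcommand{\dM}{\hat{M}}
\newcommand{\dT}{\hat{T}}
\newcommand{\dg}{\hat{\mathfrak{g}}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\ord}{ord}
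\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}

\begin{document}
\title[The fifth and sixth symmetric power $L$-functions]{On the holomorphy of the fifth and sixth symmetric power $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi$ be a cuspidal automorphic representation of $GL_2$ over a number field, not of dihedral, tetrahedral or octahedral type. We prove that the completed fifth and sixth symmetric power $L$-functions of $\pi$, twisted by any Hecke character, are entire. Nothing is assumed at any place, so the result covers Maass forms.

Both functions are quotients of entire $L$-functions. We construct a residual representation of a Levi subgroup of type $E_7$ for which an uncancelled zero of the denominator would give a pole of an Eisenstein series on $E_8$. The leading term at that pole would be square-integrable and would have a local component which is not unitary.
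\end{abstract}

\maketitle

\section{Statement of the results}

\subsection{On symmetric powers}
Let $F$ be a number field with ad\`ele ring $\bbA$. Fix a unitary cuspidal automorphic representation $\pi=\otimes_v\pi_v$ of $GL_2(\bbA)$ and a unitary Hecke character $\chi$. Write $\phi_v$ for the Langlands parameter of $\pi_v$.

Put $H=GL_2(\bbC)\times\bbC^\times$. To an algebraic representation $V$ of $H$ we attach the local factors $L_v(s,V)$ of $V\circ(\phi_v,\chi_v)$. Their product over all places, the Archimedean ones included, is $L(s,V)$. The product over the places outside a set $S$ is $L^S(s,V)$.

If $V$ is a representation of $GL_2(\bbC)$, then $V[i]$ is its extension to $H$ on which $\bbC^\times$ acts by the $i$-th power, and $V$ itself stands for $V[0]$. Set
\[
A^j=\Sym^j\otimes\det{}^{-\lfloor j/2\rfloor}.
\]
As $\chi$ varies, $L(s,A^m[1])$ runs through the completed twisted symmetric power $L$-functions $L(s,\pi,\Sym^m\otimes\chi)$.

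We say that $\pi$ is of \emph{general type} if it is not dihedral, tetrahedral or octahedral. In the three excluded cases the symmetric power $L$-functions factor into standard $L$-functions, and they can have poles. Throughout the paper $\pi$ is of general type and $m\in\{5,6\}$.

\subsection{The group $E_8$ and two parabolic subgroups}
Let $G$ be the split group of type $E_8$ over $F$, with a split maximal torus $T$ and simple roots $\Delta=\{\alpha_1,\dots,\alpha_8\}$. We use Bourbaki's numbering: the nodes $1,3,4,5,6,7,8$ form a chain and the node $2$ is joined to $4$. The invariant form with $\langle\alpha,\alpha\rangle=2$ identifies the roots of $G$ with those of the dual group $\dG\supseteq\dT$, whose Lie algebra is $\dg$.

Let $Q=LN$ be the standard parabolic subgroup obtained by deleting $\alpha_8$, so that $L$ is of type $E_7$. Let $P=MU\subseteq Q$ be obtained by deleting $\alpha_{m-1}$ as well, and let $\Delta_M$ be the set of remaining simple roots. The type of $M$ is $A_1+A_2+A_3$ for $m=5$ and $A_2+A_4$ for $m=6$.

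Let $\varpi$ be the highest root. It is the fundamental weight attached to $\alpha_8$. Let $x$ be the fundamental weight of the subsystem $E_7$ attached to $\alpha_{m-1}$. Then $x$ and $\varpi$ form an orthogonal basis of the real plane $\fa_M$ orthogonal to $\Delta_M$.

Induction is always normalized. Induced spaces consist of vectors which are finite under the standard maximal compact subgroup $K=\prod_vK_v$.

\subsection{Statements}
The main result is the following.

\begin{thmintro}\label{thm:main}
Let $\pi$ be a unitary cuspidal representation of $GL_2(\bbA)$ of general type and let $\chi$ be a unitary Hecke character. Then the completed $L$-functions
\[
L(s,\pi,\Sym^5\otimes\chi)\qquad\text{and}\qquad L(s,\pi,\Sym^6\otimes\chi)
\]
are entire.
\end{thmintro}

Since $\bbQ$ has no unramified extension, the theorem applies to every Hecke--Maass cusp form for $SL_2(\bbZ)$.

\begin{corintro}\label{cor:strips}
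The two functions of Theorem \ref{thm:main} are bounded in vertical strips, and their finite parts are entire.
\end{corintro}

\begin{corintro}\label{cor:zeros}
For $m\in\{5,6\}$ and every $s_0\in\bbC$, the central point included,
\[
\ord_{s_0}L(s,A^{m-2}\otimes A^2[1])\geq\ord_{s_0}L(s,A^{m-2}[1])+\ord_{s_0}L(s,A^{m-4}[1]).
\]
\end{corintro}

Theorem \ref{thm:main} is deduced from a statement about Eisenstein series. In Section \ref{s:CT} we assemble the lifts $\Sym^j\pi$, $j\leq4$, into a cuspidal representation $\sigma$ of $M(\bbA)$. We then construct a residual representation $\tau$ of $L(\bbA)$ whose constant term lies in $\Ind_{P\cap L}^L(\sigma\otimes e^{-x})$. For $\varphi\in\Ind_Q^G\tau$, let $E(\varphi,s)$ be the Eisenstein series with parameter $s\varpi$.

\begin{thmintro}\label{thm:Eis}
For every $\varphi\in\Ind_Q^G\tau$, the series $E(\varphi,s)$ and each of the terms \eqref{eq:CT} of its cuspidal components are holomorphic in the strip
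\begin{equation}\label{eq:strip}
\frac{m-2}{2}\leq\re s<\frac{m-1}{2}.
\end{equation}
\end{thmintro}

The holomorphy of the symmetric square $L$-function goes back to Shimura \cite{Shi} and Gelbart--Jacquet \cite{GJ}. The cube is due to Kim--Shahidi \cite{KS1,KS2} and the fourth power to Kim \cite{K2}. For the powers from five to nine, Kim--Shahidi \cite{KS3} obtained meromorphic continuation and functional equations. As far as we know, poles inside the critical strip had not been excluded for general $\pi$ for any power beyond the fourth. Newton--Thorne \cite{NT1,NT2} proved the automorphy of all symmetric powers of holomorphic and Hilbert modular forms of regular weight. Their method uses Galois representations and does not reach general Maass forms. We do not prove that $\Sym^5\pi$ or $\Sym^6\pi$ is automorphic, and we obtain nothing for higher powers.

Our starting point is the theorem of De Martino--Heiermann--Opdam \cite{DMHO} and Kazhdan--Okounkov \cite{KO}. It says that the zeroes of the zeta functions in the denominators of intertwining operators add nothing to the spherical spectrum supported on the trivial character of a split torus. Those authors prove a cancellation and deduce the shape of the spectrum. Here the implication is reversed: we show that a certain piece of spectrum cannot exist, and we deduce a cancellation.

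The idea of excluding a pole through the non-unitarity of a local component of a square-integrable residue is Kim's \cite{K1}; see also \cite{KS1}. It was used there for cuspidal data on a maximal Levi subgroup. Residual data allow us to reach \emph{quotients} of the Langlands--Shahidi $L$-functions. Eisenstein series of higher rank were used to locate the poles of Rankin--Selberg $L$-functions in the appendix to \cite{MW1}. M\"uller \cite{Mu} studied the singularities of intertwining operators with residual data in general. Jiang--Rallis \cite{JR} approached a quotient of zeta functions through a Fourier coefficient of an Eisenstein series on $G_2$.

\section{The constant term formula}\label{s:CT}

\subsection{Known analytic properties}
Put $\theta=7/64$. We collect the facts about general linear groups that will be needed.

\begin{prop}\label{prop:known}
\begin{enumerate}
\item[(a)] For $j\leq4$ the lift $\Sym^j\pi$ is a cuspidal automorphic representation of $GL_{j+1}(\bbA)$, with parameter $\Sym^j\circ\phi_v$ at every place.
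\item[(b)] Each $\pi_v$ is either tempered or induced from $(\mu|\cdot|^{\theta_v},\mu|\cdot|^{-\theta_v})$, with $\mu$ unitary and $0<\theta_v\leq\theta$.
\item[(c)] Let $\pi_1,\pi_2$ be unitary cuspidal representations of $GL_a(\bbA)$ and $GL_b(\bbA)$. The completed function $L(s,\pi_1\times\tilde\pi_2)$ satisfies the usual functional equation and has no zeroes for $\re s\geq1$. It is entire of finite order if $a\neq b$. It has a pole at $s=1$ if $\pi_1=\pi_2$.
\item[(d)] Suppose that the exponents of all local components of $\pi_i$ are at most $\theta_i$ in absolute value. The standard intertwining operator of $GL_{a+b}$ on the representation induced from $\pi_1|\det|^{u}\otimes\pi_2$ equals
\[
\frac{L(1-u,\tilde\pi_1\times\pi_2)}{L(1+u,\pi_1\times\tilde\pi_2)}\,R(u),
\]
where $R(u)$ is holomorphic and invertible for $|\re u|<1-\theta_1-\theta_2$.
\end{enumerate}
\end{prop}

\begin{proof}
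For (a) see \cite{GJ,KS2,K2,He}, and \cite{KS3} for the cuspidality. Part (b) is the bound of Kim--Sarnak \cite[Appendix 2]{K2} and Blomer--Brumley \cite{BB}. For (c) see \cite{JPSS,JS,Sh,MW1,GS}.

In (d), $R(u)$ is the product of the normalized local operators, and the scalar has been rewritten with the functional equation. For tempered data the local operators are holomorphic for $\re u>-1$ \cite[I.1, I.2]{MW1}. By multiplicativity, ours are holomorphic for $\re u>-1+\theta_1+\theta_2$. The inverse of each is the normalized operator in the opposite direction at $-u$.
\end{proof}

Suppose that the highest weights of the restriction of $V$ to $SL_2(\bbC)$ are at most $j$. Then (b) shows that
\begin{equation}\label{eq:conv}
L^S(s,V)\text{ converges absolutely and is non-zero for }\re s>1+j\theta.
\end{equation}
Moreover each $L_v(s,V)$ is holomorphic and non-zero for $\re s>j\theta$. We shall use repeatedly that $8\theta<1$.

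The Clebsch--Gordan rule gives
\begin{equation}\label{eq:quot}
L(s,A^m[1])=\frac{L(s,A^{m-2}\otimes A^2[1])}{L(s,A^{m-2}[1])\,L(s,A^{m-4}[1])}.
\end{equation}
By (a) and (c), this function is meromorphic on $\bbC$ and holomorphic for $\re s\geq1$. It satisfies a functional equation relating $(\pi,\chi,s)$ to $(\tilde\pi,\chi^{-1},1-s)$. So only the strip $\frac12\leq\re s<1$ is at issue.

\subsection{The dual side}
For $(k,i)\neq(0,0)$, let $\dg(k,i)$ be the sum of the root spaces $\dg_\gamma$ with $\langle\gamma,x\rangle=k$ and $\langle\gamma,\varpi\rangle=i$. Put
\[
V_k=\dg(k,1).
\]
The space $\dg(0,2)$ is the highest root line. The $V_k$ add up to the $56$-dimensional representation of $\fe_7$.

The derived group of $\dM$ is $SL_2\times SL_3\times SL_4$ for $m=5$ and $SL_3\times SL_5$ for $m=6$. Sorting the roots by their coefficients at $\alpha_{m-1}$ and $\alpha_8$ gives the tables below. There $\mathbf n$ is the standard representation of $SL_n$ or its dual.
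\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{c|ccccc}
m=5 & k=0 & \pm1 & \pm2 & \pm3 & \pm4\\ \hline
\dg(k,0) & & \mathbf2\otimes\mathbf3\otimes\mathbf4 & \mathbf3\otimes\wedge^2\mathbf4 & \mathbf2\otimes\mathbf4 & \mathbf3\\
V_k & \mathbf2\otimes\wedge^2\mathbf4 & \mathbf3\otimes\mathbf4 & \mathbf2\otimes\mathbf3 & \mathbf4 &
\end{array}
\]
\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{c|cccccc}
m=6 & k=\pm\frac12 & \pm1 & \pm\frac32 & \pm2 & \pm\frac52 & \pm3\\ \hline
\dg(k,0) & & \mathbf3\otimes\wedge^2\mathbf5 & & \mathbf3\otimes\mathbf5 & & \mathbf5\\
V_k & \mathbf3\otimes\mathbf5 & & \wedge^2\mathbf5 & & \mathbf3 &
\end{array}
\]
The inverse Cartan matrix of $E_7$ gives
\begin{equation}\label{eq:norm}
\langle x,x\rangle=12\quad(m=5),\qquad\langle x,x\rangle=15/2\quad(m=6).
\end{equation}

Let $\iota:SL_2(\bbC)\to\dM$ be the principal homomorphism, given by $\Sym^{n-1}$ in each factor $SL_n$. We regard $\varpi$ as a cocharacter of the centre of $\dM$, and we extend $\iota$ to $H$ as follows.
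\begin{itemize}
\item If $m=6$, then $\iota(-1)=1$. We let the centre of $GL_2(\bbC)$ map to $1$.
\item If $m=5$, then $\iota(-1)$ is central in $\dM$, acts trivially on $\dg(1,0)$ and acts by $-1$ on $V_{-3}$. Hence $\iota(-1)=\varpi(-1)$. We send a scalar matrix $\zeta$ to $\varpi(\zeta)$.
\item In both cases $\eta\in\bbC^\times$, the second factor of $H$, is sent to $\varpi(\eta)$.
\end{itemize}
Every $\dg(k,i)$ is now a representation of $H$.

\begin{lem}\label{lem:branch}
Put $\kappa=(m-3)/2$. Then $V_{-k}\cong V_k$ and $\dg(-k,0)\cong\dg(k,0)$ as representations of $H$, and
\begin{equation}\label{eq:key}
V_\kappa\cong V_{\kappa+1}\oplus A^m[1].
\end{equation}
Furthermore:
\begin{enumerate}
\item[(a)] If $m=5$, then $V_3\cong A^3[1]$, $V_2\cong A^2\otimes A^1[1]$, $V_0\cong V_1$ and $\dg(1,0)\cong\End(A^3)\oplus A^4\oplus A^2$.
\item[(b)] If $m=6$, then $V_{5/2}\cong A^2[1]$, $V_{1/2}\cong V_{3/2}\oplus A^4[1]$ and $\dg(1,0)\cong\End(A^4)\oplus A^4$.
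\item[(c)] The centralizer of $\iota(SL_2)$ in $\fe_7$ is spanned by an $\fsl_2$-triple $(e,2x,f)$.
\end{enumerate}
\end{lem}

\begin{proof}
The action of the centre of $H$ is clear from the definition of $\iota$, so we may restrict to $SL_2$. There $\mathbf n=A^{n-1}$, $\wedge^2\mathbf4=A^4\oplus A^0$ and $\wedge^2\mathbf5=A^6\oplus A^2$.

For $m=5$ we get $V_2=A^3\oplus A^1$ and $V_1\cong V_0\cong A^5\oplus A^3\oplus A^1$. For $m=6$ we get $V_{3/2}=A^6\oplus A^2$ and $V_{1/2}=A^6\oplus A^4\oplus A^2$. The formulas for $\dg(1,0)$ follow from the Clebsch--Gordan rule in the same way.

These formulas show that $\dg(1,0)$ and $\dg(-1,0)$ each contain exactly one invariant line. By the tables, $\dg(k,0)$ contains none for $|k|\geq2$. The invariants in the part of $\fe_7$ which commutes with $x$ are $\bbC x$, because $\iota$ is principal. The centralizer is reductive, and (c) follows.
\end{proof}

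\begin{rem}
The two copies of $\fsl_2$ in (c) form Dynkin's maximal subalgebra of type $A_1+A_1$ of $\fe_7$ \cite{D}. Passing from $m=5$ to $m=6$ exchanges their roles. We shall not need this.
\end{rem}

\subsection{The cuspidal datum}
The centre $Z$ of $\dM$ is a torus. So for each factor $SL_n$ the inclusion $\mu_n\subseteq Z$ extends to a cocharacter of $Z$. This gives a surjection
\[
p:\prod_nGL_n(\bbC)\times Z\to\dM
\]
which is the identity on the derived groups and on $Z$.

The homomorphisms $\iota$ and $p\circ(\Sym^{n-1})_n$ agree on $SL_2$, and both send the centre of $H$ into $Z$. They therefore differ by a homomorphism $\epsilon:H\to Z$. Through $\epsilon$, the central character of $\pi$ and $\chi$ define a unitary automorphic character $\xi$ of $GL_1^2$.

Dual to $p$ is an embedding $M\subseteq M'=\prod_nGL_n\times GL_1^2$ which identifies the derived groups. The centre of $M$ is a split torus. By Hilbert's Theorem 90, $M'$ is thus the product of $M$ and the centre of $M'$, on points over $F$, $F_v$ and $\bbA$. Restriction to $M$ therefore preserves irreducibility and cuspidality.

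\begin{defn}\label{def:S}
Let $\sigma$ be the restriction of $\bigotimes_n\Sym^{n-1}\pi\otimes\xi$ to $M(\bbA)$. Let $S$ be the finite set of places at which $\iota\circ(\phi_v,\chi_v)$ is ramified. Here an Archimedean parameter is called unramified if it factors through the absolute value.
\end{defn}

For $v\notin S$ the representation $\sigma_v$ is spherical, with parameter $\iota\circ(\phi_v,\chi_v)$. The set $S$ need not contain the Archimedean places. This choice is what makes the next lemma true.

\begin{lem}\label{lem:S}
For $v\in S$, the factor $L_v(z,A^m[1])$ is holomorphic for $\re z\geq\frac12$.
\end{lem}

\begin{proof}
This is clear if $\pi_v$ is tempered. Otherwise use the notation of Proposition \ref{prop:known}(b), and put $\eta_v=\mu\chi_v$ for $m=5$ and $\eta_v=\chi_v$ for $m=6$. The parameter of $\sigma_v$ is the product of $\varpi\circ\eta_v$ and an unramified parameter. Hence $\eta_v$ is ramified, and $L(z,\eta_v)$ has no pole with $\re z>-\frac12$. Our factor is a product of terms $L(z+j\theta_v,\eta_v)$ with $|j|\leq6$, and $6\theta<1$.
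\end{proof}

Let $w$ be a Weyl group element with $w\Delta_M\subseteq\Delta$, and let $M(w,\lambda)$ be the global intertwining operator on $\Ind_P^G\sigma$. Let $\phi=\otimes_v\phi_v$ be spherical outside $S$. Up to a non-zero constant, the formula of Gindikin--Karpelevich and Langlands \cite{La} reads
\begin{equation}\label{eq:GK}
M(w,\lambda)\phi=\prod_{(k,i)}\frac{L^S(ku+is,\dg(k,i))}{L^S(1+ku+is,\dg(k,i))}\;\bigotimes_{v\in S}M_v(w,\lambda)\phi_v\otimes\phi^{S}.
\end{equation}
Here $\lambda=ux+s\varpi$ and $\phi^S$ is the spherical vector. The product runs over the pairs $(k,i)$ whose roots are positive and are made negative by $w$.

At the places in $S$ the following standard observation is enough. For a vector-valued meromorphic function, $\ord$ denotes the degree of the first non-zero Laurent coefficient.

\begin{lem}\label{lem:local}
Let $(G',P',\nu)$ be $(L,P\cap L,x)$ or $(G,Q,\varpi)$, and write $P'=L'N'$. Let $\rho_v$ be a non-zero subrepresentation of $\Ind_{P\cap L'}^{L'}(\sigma'_v\otimes e^\mu)$, with $\sigma_v'$ irreducible and $\mu\in\fa_M$. Suppose that all positive roots made negative by $w$ lie in $N'$. Then for each $s_0\in\bbC$ there is $\phi_v\in\Ind_{P'}^{G'}\rho_v$ with
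\[
\ord_{s_0}M_v(w,\mu+s\nu)\phi_v\leq0.
\]
\end{lem}

\begin{proof}
The value of $M_v(w,\mu+s\nu)\phi_v$ at a representative of $w$ is the integral of the section over a closed subgroup $\bar N_w$ of the opposite radical $\bar N'$.

Choose $y\in\rho_v$ with $y(1)\neq0$. Choose $\Phi\in C_c^\infty(\bar N'(F_v))$ with non-zero integral over $\bar N_w$. Consider the holomorphic smooth section supported in $P'\bar N'$ which equals $\Phi\cdot y$ on $\bar N'$. For this section the value above is a non-zero vector independent of $s$.

The operators $M_v$ form a meromorphic family of continuous operators on smooth vectors; for Archimedean $v$ see \cite[10.1]{Wa}. If the lemma were false, their Laurent coefficients of degree at most $0$ would vanish on the $K_v$-finite vectors of $\Ind_{P'}^{G'}\rho_v$. They would then vanish on the smooth vectors too, which contradicts the previous paragraph.
\end{proof}

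\subsection{A residual representation of $L$}
We use two facts about automorphic forms. A form whose cuspidal components all vanish is zero \cite[I.3.4]{MW2}. A form with unitary central character is square-integrable modulo the centre if and only if the real parts of its cuspidal exponents lie in the open negative obtuse cones \cite[I.4.11]{MW2}.

\begin{prop}\label{prop:tau}
There is a non-zero representation $\tau$ of $L(\bbA)$, realized in automorphic forms which are square-integrable modulo the centre, with the following properties.
\begin{enumerate}
\item[(a)] The only non-zero cuspidal component of a form in $\tau$ is its constant term along $P\cap L$.
\item[(b)] This constant term identifies $\tau$ with a tensor product $\bigotimes_v\tau_v$ of subrepresentations $\tau_v\subseteq\Ind_{P\cap L}^L(\sigma_v\otimes e^{-x})$.
\item[(c)] For $v\notin S$, $\tau_v$ contains the spherical vector.
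\end{enumerate}
\end{prop}

\begin{proof}
The Weyl group of $E_7$ contains $-1$. So it contains an element $w_L$ with $w_L\Delta_M=\Delta_M$ and $w_Lx=-x$. Consider the Eisenstein series on $L$ with parameter $ux$, attached to a vector $\phi=\otimes_v\phi_v$ of $\Ind_{P\cap L}^Lw_L^{-1}\sigma$ which is spherical outside $S$. Its only cuspidal component is the constant term along $P\cap L$. This is the sum of the section itself and $M(w_L,ux)\phi$.

The scalar in \eqref{eq:GK} is now
\[
\prod_{k\geq1}\frac{L^S(ku,\dg(-k,0))}{L^S(1+ku,\dg(-k,0))}.
\]
All highest weights occurring here are at most $8$. By \eqref{eq:conv}, every factor other than $L^S(u,\dg(-1,0))$ is finite and non-zero at $u=1$. That factor has a pole at $u=1$, by Lemma \ref{lem:branch}(a),(b) and Proposition \ref{prop:known}(a),(c). If we choose $\phi_v$ for $v\in S$ by Lemma \ref{lem:local}, then $M(w_L,ux)\phi$ has a pole at $u=1$.

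Let $\tau$ be generated by the leading Laurent coefficient of the Eisenstein series at $u=1$. The constant term of this coefficient is the leading coefficient of $M(w_L,ux)\phi$. It is a pure tensor in $\Ind_{P\cap L}^L(\sigma\otimes e^{-x})$, spherical outside $S$. This gives (a), (b) and (c). Square-integrability holds because $-x$ is the only exponent.
\end{proof}

\subsection{The Eisenstein series on $G$}
Let $\varphi\in\Ind_Q^G\tau$, and let
\[
\varphi_P\in\bigotimes_v\Ind_Q^G\tau_v\subseteq\Ind_P^G(\sigma\otimes e^{-x})
\]
be its constant term along $P$. Put $\lambda_s=-x+s\varpi$. Let $\cW$ be the set of Weyl group elements $w$ with $w\Delta_M\subseteq\Delta$ and $w\alpha_{m-1}>0$. For $w\in\cW$, let $P_w$ be the standard parabolic subgroup defined by $w\Delta_M$.

The series $E(\varphi,s)$ is meromorphic on $\bbC$. Its cuspidal component along a standard parabolic subgroup $P'$ is the sum of the terms
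\begin{equation}\label{eq:CT}
M(w,\lambda_s)\varphi_P,\qquad w\in\cW,\quad P_w=P',
\end{equation}
and the term indexed by $w$ has exponent $w\lambda_s$. See \cite[II.1.7]{MW2}, and \cite{BL} for inducing data which are not cuspidal.

The set $\cW$ is easy to list. Pulling back the positive chamber of $P_w$ by $w$ gives a chamber $C_w$ in $\fa_M$. This is a bijection from $\cW$ onto the chambers contained in the half-plane $\{ax+b\varpi\mid a>0\}$. The walls inside this half-plane are the rays $ka+b=0$ with $V_k\neq0$. Therefore
\[
\cW=\{1\}\cup\{w_n\mid V_n\neq0\},
\]
where the positive roots made negative by $w_n$ are those of the $V_k$ with $k\leq n$, together with $\varpi$ if $n\geq0$. We also have
\begin{equation}\label{eq:chamber}
\overline{C_{w_n}}\subseteq\{ax+b\varpi\mid a\geq0,\ b\leq-na\}.
\end{equation}

\begin{lem}\label{lem:exponents}
Let $s$ lie in the strip \eqref{eq:strip}.
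\begin{enumerate}
\item[(a)] The pairs $(P_w,\re w\lambda_s)$, $w\in\cW$, are distinct.
\item[(b)] The exponent $\re w_n\lambda_s$ lies in the open negative obtuse cone, except possibly when $m=6$ and $n=-5/2$.
\item[(c)] For $m=6$, the operator $M(w_{-5/2},\lambda_s)$ is holomorphic at $s$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $c=\re s$.

(a) Suppose that $w$ and $w'$ give the same pair. Then $w^{-1}w'$ induces an isometry of $\fa_M$ which permutes the restricted roots and fixes $-x+c\varpi$. The line $\bbR x$ is the only one containing six or more restricted roots. So the isometry is diagonal in the basis $x,\varpi$. Since $c\neq0$, it is the identity. Hence $C_w=C_{w'}$.

(b) We must show that $\langle-x+c\varpi,y\rangle<0$ for all non-zero $y=ax+b\varpi$ in $\overline{C_{w_n}}$. This is clear if $a=0$. For $a>0$, \eqref{eq:chamber} gives
\[
\langle-x+c\varpi,y\rangle=-a\langle x,x\rangle+2bc\leq-a\bigl(\langle x,x\rangle+2nc\bigr).
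\]
By \eqref{eq:norm}, the bracket is at least $12-6c>0$ if $m=5$. It is at least $\frac{15}{2}-3c>0$ if $m=6$ and $n\geq-\frac32$.

(c) This is the rank one operator for $GL_3\times GL_1\subseteq GL_4$ at the argument $s+\frac52$. Its defining integral converges when the real part of the argument exceeds $2$.
\end{proof}

\section{Non-unitarity and the holomorphy of the Eisenstein series}\label{s:unitary}

\subsection{A local obstruction}
Let $v$ be a finite place with residue field of order $q$. We need one consequence of the classification of the spherical unitary dual.

\begin{thm}[Barbasch--Moy, Barbasch, Barbasch--Ciubotaru]\label{thm:BC}
Let $t'\in\dT$ be a compact element, with centralizer $\fh$ in $\dg$, and let $\mu$ be a real element of the Lie algebra of $\dT$. Let $(e,h,f)$ be an $\fsl_2$-triple in $\fh$, with centralizer $\fz$ in $\fh$. Assume that
\begin{itemize}
\item $\mu=h/2+\nu$ with $\nu\in\fz$;
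\item $e$ lies in the open orbit of the centralizer of $(t',\mu)$ on the $1$-eigenspace of $\ad\mu$ in $\fh$.
\end{itemize}
If the spherical representation of $G(F_v)$ with Satake parameter $t'q^{\mu}$ is unitary, then $|\gamma(\nu)|<1$ for the root $\gamma$ of every ideal of $\fz$ isomorphic to $\fsl_2$.
\end{thm}

Indeed, \cite{BM1,BM2} reduce the question to the spherical module with real parameter $\mu$ for the graded Hecke algebra of $\fh$. By \cite{Ba} and \cite[Theorem 1.1]{BC}, unitarity then forces $\nu$ into the generic spherical complementary series of $\fz$. For a factor $\fsl_2$ this is the condition $|\gamma(\nu)|<1$. The only exception to this implication is the orbit $4A_1$ of $E_8$. There $\fz=\mathfrak{sp}_8$, which has no ideal $\fsl_2$.

At a finite place where $\pi$ is unramified, let $t_v\in GL_2(\bbC)$ be the Satake parameter of $\pi_v$.

\begin{lem}\label{lem:places}
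There are infinitely many $v$ with $0<|\tr t_v|<2$.
\end{lem}

\begin{proof}
Put $b_v=|\tr t_v|^2=1+\tr A^2(t_v)$. Then
\[
b_v(4-b_v)=2+\tr A^2(t_v)-\tr A^4(t_v).
\]
Since $8\theta<1$, the higher prime powers contribute a bounded amount to the logarithms of the corresponding Euler products. Hence, as $u\to1^+$,
\[
\sum_vb_v(4-b_v)q_v^{-u}=\log\left|\frac{\zeta_F(u)^2L(u,A^2)}{L(u,A^4)}\right|+O(1).
\]
By Proposition \ref{prop:known}(a),(c) the right side tends to $+\infty$. So $0<b_v<4$ infinitely often.
\end{proof}

\begin{prop}\label{prop:nonunitary}
Let $v$ be a place as in Lemma \ref{lem:places} at which $\chi$ is unramified, and let $s_0$ lie in the strip \eqref{eq:strip}. Then the spherical subquotient of $\Ind_P^G(\sigma_v\otimes e^{\lambda_{s_0}})$ is not unitary.
\end{prop}

\begin{proof}
Put $c=\re s_0$ and $\lambda=-x+c\varpi$. The matrix $t_v$ is the product of a scalar of modulus one and a compact element $t\in SL_2(\bbC)$ with non-zero real trace. The Satake parameter of the subquotient is therefore
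\[
t'q^{-\lambda},\qquad t'=\iota(t)\varpi(\eta),\qquad|\eta|=1.
\]
Suppose that the subquotient is unitary.

We first show that $\eta=\pm1$. The representation is Hermitian, so $t'q^{-\lambda}$ is conjugate to $t'q^{\lambda}$. Thus $t'$ has the same characteristic polynomial on the eigenspaces of $\ad\lambda$ for $r$ and for $-r$. These two spaces are dual to each other and $t'$ is compact. Hence the polynomial has real coefficients. Now $\ad\lambda$ acts on $\dg(k,i)$ by $ic-k$.
\begin{itemize}
\item Let $m=5$, so that $\frac32\leq c<2$. The eigenspaces for $c+3$ and $c+2$ are exactly $V_{-3}$ and $V_{-2}$. The traces of $t'$ on them differ by $\eta\tr t$. So $\eta$ is real.
\item Let $m=6$, so that $2\leq c<\frac52$. The eigenspaces for $c+\frac52$ and $2c$ are exactly $V_{-5/2}$ and $\dg(0,2)$. The determinants of $t'$ on them are $\eta^3$ and $\eta^2$. So $\eta$ is real.
\end{itemize}

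Let $\mathfrak s$ be the copy of $\fsl_2$ attached to the highest root $\varpi$. It commutes with $\fe_7$ and with $\varpi(\pm1)$. Hence the centralizer $\fh$ of $t'$ contains $\mathfrak s$. It also contains the triple $(e,2x,f)$ of Lemma \ref{lem:branch}(c). We apply Theorem \ref{thm:BC} with $\mu=-\lambda$, $h=2x$ and $\nu=-c\varpi$.

The eigenvalues of $\ad\mu$ on the spaces $\dg(k,\pm1)$ are not integers. Those on $\dg(0,\pm2)$ have absolute value $2c\geq3$. So the $1$-eigenspace of $\ad\mu$ in $\fh$ is the $2$-eigenspace of $\ad h$ in $\fh\cap\fe_7$. The orbit of $e$ is open in this space, by the representation theory of $\fsl_2$.

The triple has no invariants in $\bigoplus_k\dg(k,\pm1)$. For $m=6$ this is because the weights of $h$ are odd there. For $m=5$ it is because $\dim V_0=\dim V_1$. Therefore $\mathfrak s\subseteq\fz\subseteq\fe_7\oplus\mathfrak s$, and $\mathfrak s$ is an ideal of $\fz$. Theorem \ref{thm:BC} gives $2c=|\langle\varpi,\nu\rangle|<1$, a contradiction.
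\end{proof}

\subsection{Finalizing the proof of Theorem \ref{thm:Eis}}
Let $s_0$ lie in the strip \eqref{eq:strip}. Let $d\geq0$ be the least integer for which all the functions $(s-s_0)^dM(w,\lambda_s)\varphi_P$, $w\in\cW$, are holomorphic at $s_0$. Then $(s-s_0)^dE(\varphi,s)$ is holomorphic at $s_0$ too. Otherwise its leading coefficient would be a non-zero automorphic form with no cuspidal components. Let $\Psi$ be its value at $s_0$. We have to show that $d=0$.

Suppose that $d\geq1$. At least one term of \eqref{eq:CT} contributes to $\Psi$. By Lemma \ref{lem:exponents}(a), different terms cannot cancel, so $\Psi\neq0$.

The term with $w=1$ is entire and does not contribute. By Lemma \ref{lem:exponents}(c), neither does the term $w_{-5/2}$ when $m=6$. By Lemma \ref{lem:exponents}(b), every cuspidal exponent of $\Psi$ therefore has its real part in the open negative obtuse cone. So $\Psi$ is square-integrable.

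Choose a place $v$ as in Proposition \ref{prop:nonunitary} such that $\varphi$ is fixed by $K_v$. Then $\Psi$ is an eigenvector of the spherical Hecke algebra at $v$, with the Satake parameter of $\Ind_P^G(\sigma_v\otimes e^{\lambda_{s_0}})$. The corresponding spherical function is a multiple of a diagonal matrix coefficient of $L^2(G(F)\backslash G(\bbA))$, so it is positive definite. This contradicts Proposition \ref{prop:nonunitary}. \qed

\section{Proof of Theorem \ref{thm:main}: Comparison with the $L$-functions}\label{s:main}

Put $z=s-\kappa$. The strip \eqref{eq:strip} becomes $\frac12\leq\re z<1$. Fix a point $z_0$ in it, and put $s_0=z_0+\kappa$. We estimate the order at $s_0$ of the term \eqref{eq:CT} indexed by $w_{\kappa+1}$, using the factorization
\begin{equation}\label{eq:factor}
M(w_{\kappa+1},\lambda_s)=M(w',w_\kappa\lambda_s)\,M(w_\kappa,\lambda_s),\qquad w'=w_{\kappa+1}w_\kappa^{-1}.
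\end{equation}
The right-hand operator will supply the numerator of $L(z,V_\kappa)/L(z,V_{\kappa+1})$, and the left-hand one the denominator.

\begin{lem}\label{lem:num}
There is $\varphi\in\Ind_Q^G\tau$ with
\[
\ord_{s_0}M(w_\kappa,\lambda_s)\varphi_P\leq\ord_{z_0}L^S(z,V_\kappa).
\]
\end{lem}

\begin{proof}
By Proposition \ref{prop:tau} we may take for $\varphi_P$ a pure tensor which is spherical outside $S$. We choose its components in $S$ by Lemma \ref{lem:local}. The scalar in \eqref{eq:GK} is
\[
\frac{L^S(2s,\dg(0,2))}{L^S(2s+1,\dg(0,2))}\prod_{k\leq\kappa}\frac{L^S(s-k,V_k)}{L^S(s-k+1,V_k)}.
\]
The only factor with argument $z$ is $L^S(z,V_\kappa)$. The factors with argument $z+1$ combine to
\[
\frac{L^S(z+1,V_{\kappa-1})}{L^S(z+1,V_\kappa)}.
\]
By Lemma \ref{lem:branch} this quotient is $1$ if $m=5$ and $L^S(z+1,A^4[1])$ if $m=6$. It is finite and non-zero at $z_0$ by \eqref{eq:conv}, since $\frac32>1+4\theta$. All remaining arguments have real part at least $\frac52$, so \eqref{eq:conv} applies to those factors as well.
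\end{proof}

\begin{lem}\label{lem:den}
The operator $L^S(z,V_{\kappa+1})\,M(w',w_\kappa\lambda_s)$ is holomorphic and invertible at $s_0$.
\end{lem}

\begin{proof}
The chambers of $w_\kappa$ and $w_{\kappa+1}$ are adjacent. The roots which vanish on their common wall are those of $M$ and, up to sign, those of $V_{\kappa+1}$. By the tables they form a system of type $A_3+A_4$. So $M(w',\cdot)$ is the rank one operator attached to $GL_3\times GL_2\subseteq GL_5$ if $m=5$, and to $GL_3\times GL_1\subseteq GL_4$ if $m=6$. Here we use that intertwining integrals only involve the derived group.

The argument of this operator is $u=s-\kappa-1=z-1$. Its cuspidal data $(\pi_1,\pi_2)$ are unitary twists of $(\Sym^2\pi,\pi)$ if $m=5$ and of $(\Sym^2\pi,1)$ if $m=6$. Its Rankin--Selberg function is $L(\,\cdot\,,V_{\kappa+1})$. By Proposition \ref{prop:known}(d) it equals
\[
\frac{L(2-z,V_{\kappa+1}^*)}{L(z,V_{\kappa+1})}\,R(z-1).
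\]
The operator $R(z-1)$ is holomorphic and invertible at $z_0$, because $|\re(z_0-1)|\leq\frac12<1-3\theta$. The numerator is finite and non-zero at $z_0$, by Proposition \ref{prop:known}(c). Finally, the local factors $L_v(z,V_{\kappa+1})$ are finite and non-zero at $z_0$, because $3\theta<\frac12$. So the denominator may be replaced by $L^S(z,V_{\kappa+1})$.
\end{proof}

\subsection{Proof of the main theorem and its corollaries}
\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $\varphi$ as in Lemma \ref{lem:num}. Theorem \ref{thm:Eis}, the factorization \eqref{eq:factor}, the two lemmas above and \eqref{eq:key} give
\begin{align*}
0&\leq\ord_{s_0}M(w_{\kappa+1},\lambda_s)\varphi_P\\
&\leq\ord_{z_0}L^S(z,V_\kappa)-\ord_{z_0}L^S(z,V_{\kappa+1})=\ord_{z_0}L^S(z,A^m[1]).
\end{align*}
By Lemma \ref{lem:S}, the completed function $L(z,A^m[1])$ is also holomorphic at $z_0$. Together with \eqref{eq:quot}, this shows that it is holomorphic for $\re z\geq\frac12$.

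The same holds for $(\tilde\pi,\chi^{-1})$, since $\tilde\pi$ is again of general type. The functional equation then gives holomorphy for $\re z\leq\frac12$.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:strips} and \ref{cor:zeros}]
Corollary \ref{cor:zeros} follows from Theorem \ref{thm:main} and \eqref{eq:quot}.

By \eqref{eq:quot}, the entire function $L(s,A^m[1])$ is a quotient of entire functions of finite order, so it has finite order. It is bounded on vertical lines far to the right, by \eqref{eq:conv} and Stirling's formula. By the functional equation it is also bounded on vertical lines far to the left. The Phragm\'en--Lindel\"of principle bounds it in between. The finite part is entire because the Archimedean factors have no zeroes.
\end{proof}

\end{document}
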